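\documentclass[11pt]{article}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{maintheorem}{Main Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathrm{d}}

\title{Integrable Systems without Quantum Momentum Maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In this note we show that a completely integrable system need not have a deformation quantization, whichever star product and quantum corrections are used. We give an explicit integrable cubic Hamiltonian on $\R^4$ whose quantizations have only trivial formal integrals of motion. We also show that there are integrable geodesic flows on the two-sphere, and integrable systems on closed symplectic four-manifolds, which cannot be quantized.
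\end{abstract}

\tableofcontents

\section{Introduction}

Hamiltonian symmetries are under good control in deformation quantization \cite{BFFLS} as long as they preserve a connection. Let a Lie algebra $\mathfrak g$ act on a connected symplectic manifold $(M,\omega)$ with momentum map $J_0$ and an invariant connection. Building on \cite{Xu,MN}, Reichert and Waldmann \cite{RW} classified the invariant star products with quantum momentum map by a characteristic class in
\[
\frac{[\omega-J_0]}{\nu}+\mathrm H^2_{\mathfrak g}(M)[[\nu]].
\]
In particular, such pairs exist. The Poisson case was treated in \cite{ENST}. Without an invariant connection there may be no invariant star product \cite{Tang}.

For many purposes one needs much less than invariance. It suffices to have some star product $\star$ and some deformation $\mathbf J=J_0+\nu J_1+\cdots$ with
\begin{equation}\label{eq:cov}
[\mathbf J(\xi),\mathbf J(\eta)]_\star=\nu\,\mathbf J([\xi,\eta])
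\qquad\text{for all }\xi,\eta\in\mathfrak g,
\end{equation}
compare \cite{ACMP}. The most prominent case is that of a completely integrable system, where $\mathfrak g$ is abelian of dimension $\frac12\dim M$. Solvability of \eqref{eq:cov} is then the old question whether classical integrability implies quantum integrability, see e.g.\ \cite{Hie,GvS,BMMT}.

It is known that a \emph{fixed} quantization rule can destroy commutativity \cite{Car,Hie,MRS}. In Hietarinta's examples \cite{Hie} corrections of order $\nu^2$ restore it. There are positive results for Lagrangian fibre bundles \cite{RY} and for large classes of quadratic integrals \cite{MT}. Garay and van Straten \cite{GvS} attached to an integrable system a sequence of obstructions, called anomalies, and proved that they vanish under additional hypotheses, see also \cite{ST}. To our knowledge, no system was known for which they cannot be removed. We answer the question in the negative, both for polynomial systems and for systems with compact fibres.

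\begin{maintheorem}[Polynomial systems]\label{thm:A}
On $\R^4$, with positions $x,y$ and momenta $p,q$, the polynomials
\begin{align*}
f&=5x(x-y)\,p+y(7x-3y)\,q,\\
g&=x^4\Big(x^2(5p+3q)^2+xy\,(850p^2+700pq+114q^2)+25y^2(p+7q)^2\Big)^5
\end{align*}
form a completely integrable system, and all complex fibres of $(f,g)$ have dimension two. Let $\star$ be any star product near the origin and let $F=f+\nu F_1+\cdots$ have arbitrary smooth coefficients. If $[F,G]_\star=0$, then the Taylor series of $G$ at the origin is $\sum_{j,k}c_{jk}\nu^jF^{\star k}$ with constants $c_{jk}$. In particular, $(f,g)$ has no quantization.
\end{maintheorem}

Thus it does not help to replace $g$ by another analytic integral. The dimension and the degree of $f$ are minimal: for one degree of freedom there is nothing to solve, and the Weyl--Moyal product preserves all integrals of a Hamiltonian of degree at most two.

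\begin{maintheorem}[Compact fibres]\label{thm:B}
Arbitrarily $C^\infty$-close to the round metric there is a smooth Riemannian metric on $S^2$ whose kinetic energy $H$ has an independent integral $Q$, cubic in the momenta, such that $(H,Q)$ has no quantization for any star product on $T^*S^2$. Moreover, every closed symplectic four-manifold containing a Lagrangian sphere carries a smooth completely integrable system without quantization.
\end{maintheorem}

Both proofs reduce the problem to one about commuting differential operators. In the first case, regularity of an operator along two invariant lines forces a polynomial to vanish on two arithmetic progressions with different steps. Classically both progressions collapse to one point, so fewer zeros are needed. The same mechanism gives anomalies of arbitrarily high order. In the second case we prove a rigidity statement: a quantum integral whose symbol has no reflection symmetry forces the metric to be real-analytic. We apply it to smooth metrics of the kind found by Kiyohara \cite{Kiy}. The idea that an excess of integrability conditions forces analyticity appears, for classical superintegrable metrics, in \cite{Mat}.

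The flows in Main Theorem~\ref{thm:A} are not complete and the systems in Main Theorem~\ref{thm:B} are not analytic. We leave open whether a real-analytic system with compact fibres can be anomalous.

Section~\ref{sec:prelim} fixes the notion of quantization and passes to differential operators. Section~\ref{sec:poly} treats a family of polynomial systems and proves the first main theorem. The rigidity statement is the subject of Section~\ref{sec:analytic}. In Section~\ref{sec:geodesic} we construct the metrics and prove the second main theorem.

\section{Preliminaries}\label{sec:prelim}

Functions and operators may have complex coefficients, and our sign convention is $\{p,x\}=1$. A star product is an associative product $u\star v=uv+\sum_{k\ge1}\nu^kC_k(u,v)$ on $C^\infty(M)[[\nu]]$, where the $C_k$ are bidifferential operators vanishing on constants and $C_1(u,v)-C_1(v,u)=\{u,v\}$.

\begin{definition}[Quantization of an integrable system]
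A completely integrable system on a symplectic manifold $M$ of dimension $2d$ is a tuple $(f_1,\dots,f_d)$ of real Poisson commuting functions whose differentials are independent almost everywhere. A quantization consists of a star product $\star$ and series $F_i\in f_i+\nu C^\infty(M)[[\nu]]$ with $[F_i,F_j]_\star=0$ for all $i,j$.
\end{definition}

No invariance, reality or homogeneity is imposed. Star products restrict to open subsets. On a contractible symplectic manifold any two of them are intertwined by a series $\mathrm{id}+\sum_{k\ge1}\nu^kT_k$ of differential operators \cite{BCG}. Such an equivalence preserves classical limits and acts on Taylor series. All our obstructions live on contractible open subsets of $T^*\R^2$, so we may use the standard-ordered product
\begin{equation}\label{eq:std}
u\star v=\sum_{i,j\ge0}\frac{\nu^{i+j}}{i!\,j!}\,(\partial_p^i\partial_q^ju)\,(\partial_x^i\partial_y^jv).
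\end{equation}

Taylor expansion at the origin, or along the zero section over a disc $U\subseteq\R^2$, is a homomorphism into $R[[p,q,\nu]]$ with the product \eqref{eq:std}. Here $R=\C[[x,y]]$ or $R=C^\infty(U)$, respectively. Give $p$, $q$ and $\nu$ \emph{degree} one. Substituting $p\mapsto\nu\partial_x$ and $q\mapsto\nu\partial_y$, with the derivatives to the right, we write every element as
\[
G=\sum_{N\ge0}\nu^NG_{(N)},
\]
where $G_{(N)}$ is a differential operator of order at most $N$ with coefficients in $R$. The product becomes composition. The part of degree $N$ of the classical limit $G|_{\nu=0}$ is the symbol of order $N$ of $G_{(N)}$. If two elements commute, so do their lowest non-zero components.

\begin{lemma}\label{lem:lift}
Let $R=\C[[x,y]]$ and $N_0\le\infty$. Let $F_{(0)}=0$ and let $F_{(1)}$ have order one. Suppose that every operator of order less than $N_0$ commuting with $F_{(1)}$ is a polynomial in $F_{(1)}$. Then every $G$ commuting with $F$ equals some $\sum c_{jk}\nu^jF^{\star k}$ in all degrees less than $N_0$.
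\end{lemma}

\begin{proof}
Let $G_{(N)}$ be the lowest non-zero component, with $N<N_0$. It commutes with $F_{(1)}$, so $G_{(N)}=\sum_{k\le N}c_kF_{(1)}^k$. Then $G-\sum_kc_k\nu^{N-k}F^{\star k}$ commutes with $F$ and starts in higher degree. Now iterate.
\end{proof}

\section{Polynomial Systems}\label{sec:poly}

Fix coprime positive integers $r,s$ and a factorization $r+s=mn$ with $n\ge2$. Put
\[
z=x+y,\qquad k_x=sz-(m+1)ny,\qquad k_y=k_x+nz,\qquad
Y=xk_x\,\partial_x+yk_y\,\partial_y,
\]
and let $f=xk_xp+yk_yq$ be the symbol of $Y$. The Hamiltonian of Main Theorem~\ref{thm:A} belongs to $(r,s,m,n)=(3,5,4,2)$.

The field $Y$ can be rectified by rational functions. Since $n$ does not divide $s$, we may define
\[
I=\frac{x^ry^s}{z^{(m+1)n}}
\qquad\text{and}\qquad
t=\frac1{z^{m+1}}\sum_{i=0}^m\binom mi\frac{x^{m-i}y^i}{in-s}.
\]
From $Y(z)=(k_x+ny)z$ one gets $Y(I)=0$, and one sees that $Y$ multiplies $x^{m-i}y^i/z^{m+1}$ by $(in-s)z$. Hence $Y(t)=1$. The pole of $t$ along $z=0$ has order exactly $m+1$, because
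\[
\sum_{i=0}^m\binom mi\frac{(-1)^i}{in-s}=\frac{m!\,n^m}{\prod_{i=0}^m(in-s)}\neq0.
\]
The functions $I$ and $t$ are homogeneous of degrees $-n$ and $-1$. With the Euler field $E=x\partial_x+y\partial_y$, the vector field
\begin{equation}\label{eq:theta}
\theta=-\tfrac1n\,(E+tY)
\end{equation}
therefore satisfies $\theta(I)=I$ and $\theta(t)=0$. So $Y=\partial_t$ and $\theta=I\partial_I$ in the local coordinates $(I,t)$. We write $\vartheta$ for the symbol of $\theta$.

Give $x,y$ \emph{weight} $1$ and $\partial_x,\partial_y$ weight $-1$, and put
\[
\mu=\frac{(m+1)n^2}{(m+1)(n-1)-1}.
\]
The following lemma is the key to the first main theorem.

\begin{lemma}\label{lem:key}
Let $\varphi$ be a linear form. Let $L\ne0$ be a polynomial differential operator of order $N$, homogeneous of weight $w$, which commutes with $Y+\varphi$. Then either $N=w$ and the principal symbol of $L$ is a multiple of $f^w$, or there are integers $J\ge1$ and $k\le N$ with
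\begin{equation}\label{eq:ineq}
(r+s-1)J\le k\le\mu J.
\end{equation}
\end{lemma}

\begin{proof}
Write $\varphi=c_1k_x+c_2k_y$ and put $u=x^{c_1}y^{c_2}$, so that $Y+\varphi=u^{-1}Yu$. The operator $uLu^{-1}$ has rational coefficients, has weight $w$ and commutes with $Y$. Write it as $\sum c_{il}\theta^iY^l$. Then $c_{il}$ is a rational function, homogeneous of degree $w-l$, with $Y(c_{il})=0$. By \eqref{eq:theta} it is a constant multiple of $I^{-(w-l)/n}$. As $r$ and $s$ are coprime, only the integer powers of $I$ are rational. Hence
\begin{equation}\label{eq:normal}
uLu^{-1}=\sum_{j\in\Z,\ nj\le w}I^{-j}P_j(\theta)\,Y^{w-nj}
\end{equation}
with finitely many non-zero polynomials $P_j$. The principal symbol of $L$ is
\[
\sigma=\sum_j\pi_j\,I^{-j}\vartheta^{N-w+nj}f^{w-nj}
\]
with constants $\pi_j$. Let $J$ be the largest index with $\pi_J\ne0$, and put $k=N-w+nJ$. Then $k=\deg P_J$ and $0\le k\le N$.

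\emph{The line $z=0$.} Near a point of this line other than the origin choose a root $\rho=I^{1/n}$. It is meromorphic with a pole of order $m+1$. We factorize
\[
\sigma=\pi_J\,I^{-J}f^{w-nJ}\prod_{l=1}^k(\vartheta-\lambda_l\rho f),
\]
where the family of constants $\lambda_l$ is invariant under multiplication by $n$-th roots of unity. We estimate the order of vanishing of each factor along the hypersurface $z=0$ in $\C^4$. The order of $f$ is zero, and
\[
\vartheta-\lambda\rho f=-\tfrac1n\big(xp+yq+(t+n\lambda\rho)f\big).
\]
The function $-t/(n\rho)$ is holomorphic, non-zero and homogeneous of degree zero. So it takes a constant value $\lambda_0\neq0$ on the line. For $\lambda\ne\lambda_0$ the factor has order $-(m+1)$. For $\lambda=\lambda_0$ it has order at most one. Indeed, the vector field $\theta-\lambda_0\rho Y$ maps the local equation $I^{-1/((m+1)n)}$ of the line to a non-zero multiple of itself. By the symmetry, at most $k/n$ of the $\lambda_l$ equal $\lambda_0$. Since $\sigma$ is a polynomial, we obtain
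\[
0\le(m+1)nJ+\frac kn-(m+1)\Big(k-\frac kn\Big),
\]
that is, $k\le\mu J$. If $J\le0$, then $J=k=0$ and $\sigma=\pi_0f^w$. So assume $J\ge1$.

\emph{The coordinate axes.} Near a point of $x=0$ other than the origin, $t$ and $\xi=I^{1/r}$ are holomorphic, and $\xi$ is $x$ times a unit. They are coordinates because $Y(t)=1$ and $Y(\xi)=0$. Here $Y=\partial_t$ and $\theta=\frac1r\xi\partial_\xi$, and $u$ is $\xi^{c_1}$ times a unit. Since $L$ is holomorphic, so is
\[
\sum_j\xi^{-rj}P_j\Big(\frac{\xi\partial_\xi+c_1}r\Big)\partial_t^{\,w-nj}.
\]
The summands contain different powers of $\partial_t$, so each operator $\xi^{-rj}P_j((\xi\partial_\xi+c_1)/r)$ is holomorphic. Apply the one with $j=J$ to $1,\xi,\dots,\xi^{rJ-1}$, and repeat the argument along $y=0$. It follows that $P_J$ vanishes on both sets
\[
\Big\{\frac{c_1+i}r:0\le i<rJ\Big\}
\qquad\text{and}\qquad
\Big\{\frac{c_2+i}s:0\le i<sJ\Big\}.
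\]
Two common elements differ by a number in $\frac1r\Z\cap\frac1s\Z=\Z$ of absolute value less than $J$. Thus there are at most $J$ common elements, and $k\ge(r+s-1)J$.
\end{proof}

For the classical symbol $I^{-J}\vartheta^k$, regularity along the axes only requires $k\ge\max(r,s)J$. The gap between $\max(r,s)$ and $r+s-1$ is the source of the anomaly.

\begin{proposition}\label{prop:commutant}
Let $\varphi\in\C[[x,y]]$, and let $L$ be a differential operator of order $N$ with coefficients in $\C[[x,y]]$ commuting with $Y+\varphi$. If $N<r+s-1$ or $\mu<r+s-1$, then $L$ is a polynomial in $Y+\varphi$.
\end{proposition}

\begin{proof}
We may assume $\varphi(0)=0$. The component of lowest weight of $Y+\varphi$ is then $Y+\varphi_1$, where $\varphi_1$ is the linear part of $\varphi$. It commutes with the component $L_w$ of lowest weight of $L$. Our hypothesis excludes \eqref{eq:ineq}, so $0\le w\le N$ and $L_w$ has principal symbol $cf^w$. The operator $L_w-c(Y+\varphi_1)^w$ has weight $w$ and order less than $w$. By Lemma~\ref{lem:key} it vanishes. Hence $L-c(Y+\varphi)^w$ has order at most $N$ and starts in higher weight. Since $w\le N$ at every step, we reach zero after finitely many steps.
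\end{proof}

\begin{proof}[Proof of Main Theorem~\ref{thm:A}]
Write $g=x^4K^5$ with $K=x^2A+xyB+y^2C$, where
\[
A=(5p+3q)^2,\qquad B=850p^2+700pq+114q^2,\qquad C=25(p+7q)^2.
\]
We have $\{f,\cdot\}=Y+xD_1+yD_2$ with $D_1=-10p\,\partial_p+(5p-7q)\partial_q$ and $D_2=(5p-7q)\partial_p+6q\,\partial_q$. One computes $(D_1+14)A=0$, $(D_2-10)C=0$ and
\begin{align*}
(D_1+16)B&=100p^2+440pq+228q^2=-(D_2-14)A,\\
(D_1+18)C&=1700p^2+12600pq+4900q^2=-(D_2-12)B.
\end{align*}
These are the coefficients of $x^3$, $y^3$, $x^2y$ and $xy^2$ in the identity $\{f,K\}=-4(x-y)K$. Together with $\{f,x\}=5(x-y)x$ this gives $\{f,g\}=0$.

The polynomial $f$ is irreducible. It does not divide $K$, as the coefficient of $p^2$ in $K$ is not divisible by $x$. So the zero fibre of $(f,g)\colon\C^4\to\C^2$ has dimension two. By homogeneity and semicontinuity the same holds for all fibres. In particular, $f$ and $g$ are independent.

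After Taylor expansion we have $F_{(0)}=0$ and $F_{(1)}=Y+\varphi$ with $\varphi=F_1|_{p=q=0}$. For $(r,s,m,n)=(3,5,4,2)$ we get $\mu=5<7=r+s-1$. Proposition~\ref{prop:commutant} and Lemma~\ref{lem:lift} with $N_0=\infty$ give the assertion about $G$. Finally, $g$ is not a power series in $f$.
\end{proof}

\begin{corollary}
For every $d\ge2$, the polynomial system $(f,g,x_3,\dots,x_d)$ on $\R^{2d}$ has no quantization.
\end{corollary}

\begin{proof}
Let $(F,G,X_3,\dots,X_d)$ be a quantization, expanded at the origin in standard ordering. Suppose $X_i=x_i+\nu^kh_i+O(\nu^{k+1})$ for all $i\ge3$, with $k\ge1$. Commutativity gives $\partial_{p_i}h_j=\partial_{p_j}h_i$, so $h_i=\partial_{p_i}S$ for some $S$. The automorphism $\exp(-\nu^{k-1}[S,\cdot\,]_\star)$ removes the $h_i$. Hence we may assume $X_i=x_i$. Then $F$ and $G$ do not depend on $p_3,\dots,p_d$. Setting $x_3=\dots=x_d=0$ gives commuting formal series with classical limits $f$ and $g$, which we have just excluded.
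\end{proof}

Other members of the family show that no fixed number of orders decides whether a system can be quantized.

\begin{theorem}[Anomalies of high order]
Let $N\ge3$ be odd and $(r,s,m,n)=(2,N,1,N+2)$. Then $f$ and $g_N=I^{-1}\vartheta^N$ form a polynomial completely integrable system without quantization. Nevertheless, they are the classical limits of polynomials $F,G$ with $[F,G]_\star=O(\nu^{N+1})$.
\end{theorem}

\begin{proof}
Let $P(\lambda)=\prod_{i=0}^{N-1}(\lambda-i/N)$ and choose $c\in\C$ with $P(\frac c2)=P(\frac{c+1}2)$. The operator $L=x^{-c}I^{-1}P(\theta)x^c$ has principal symbol $g_N$ and commutes with $Y+ck_x$. We examine its possible poles, using the local coordinates $\xi$ from the proof of Lemma~\ref{lem:key}.

Along $y=0$ we have $I^{-1}P(\theta)=N^{-N}\partial_\xi^N$, which is regular. Along $z=0$ the operator $\theta^i$ has a pole of order at most $2i$, since $z^2\theta$ is polynomial and tangent to the line. As $I^{-1}$ vanishes there to order $2n>2N$, there is no pole. Along $x=0$ the operator $L-P(\frac c2)I^{-1}$ is regular, because $P((\xi\partial_\xi+c)/2)-P(\frac c2)$ is divisible by $\xi\partial_\xi(\xi\partial_\xi-1)=\xi^2\partial_\xi^2$.

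Thus $L_0=L-L(1)$ has polynomial coefficients, and $[Y+ck_x,L_0]$ has order zero. Take $F=\nu(Y+ck_x)$ and $G=\nu^NL_0$. Their classical limits commute, and they are independent because $Y$ and $\theta$ are. If a quantization existed, Proposition~\ref{prop:commutant} and Lemma~\ref{lem:lift} with $N_0=N+1$ would make $g_N$ a multiple of $f^N$.
\end{proof}

\section{Analyticity}\label{sec:analytic}

Let $H$ be the kinetic energy of a smooth Riemannian metric on a surface, and let $Q$ be a homogeneous polynomial in the momenta. We call $(H,Q)$ \emph{analytic} at a point if, in some smooth chart around it, all coefficients of $H$ and $Q$ are real-analytic.

We shall use elliptic regularity in the following form. Consider equations $\mathcal E_i(u)=0$, polynomial in the unknowns $u_j$ and their derivatives. Suppose there are integers $s_i,t_j$ such that $\mathcal E_i$ has order at most $s_i+t_j$ in $u_j$. The \emph{symbol} of the system along a solution is the matrix
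\[
\sigma_{ij}(\kappa)=\sum_{|\alpha|=s_i+t_j}\frac{\partial\mathcal E_i}{\partial(\partial^\alpha u_j)}\,(\mathrm i\kappa)^\alpha.
\]
Morrey's theorem \cite{Mor} says that a smooth solution of a square system is real-analytic wherever $\sigma(\kappa)$ is invertible for all real $\kappa\neq0$. Complex unknowns are covered by taking real and imaginary parts.

\begin{lemma}\label{lem:morrey}
Let $u$ be a smooth solution of such a system, not necessarily square. If at some point $\sigma(\kappa)$ is injective for all real $\kappa\ne0$, then $u$ is real-analytic near that point.
\end{lemma}

\begin{proof}
Put $s=\max s_i$ and replace $\mathcal E_i$ by all its derivatives of order $s-s_i$. The symbol stays injective, and now all $s_i$ equal $s$. Apply the matrix operator with constant coefficients whose symbol is the adjoint $\sigma(\kappa)^*$ at the given point. The result is a square system with orders $(s+t_i)+(s+t_j)$, and its symbol at that point is the invertible matrix $\sigma^*\sigma$.
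\end{proof}

\begin{theorem}[Quantum integrals force analyticity]\label{thm:analytic}
Let $\hat H$ and $L$ be commuting differential operators on a surface, with smooth coefficients and principal symbols $H$ and $Q$. If $Q$ is invariant under no orthogonal reflection of the cotangent plane at some point, then $(H,Q)$ is analytic at this point.
\end{theorem}

\begin{proof}
Choose an isothermal coordinate $\zeta$. Conjugating both operators by $\mathrm e^\chi$, where $\chi$ is a local solution of a $\bar\partial$-equation, we achieve
\[
\hat H=w\,\partial_\zeta\partial_{\bar\zeta}+h\,\partial_{\bar\zeta}+v,\qquad w>0.
\]
Regard $[\hat H,L]=0$ as a system for $w,h,v$ and the coefficients of $L$. Write $\hat H=\sum h_\alpha\partial^\alpha$ and $L=\sum l_\beta\partial^\beta$, and let $N$ be the order of $L$. The coefficient of $\partial^\gamma$ in the commutator is a linear combination of terms $h_\alpha\partial^\epsilon l_\beta$ and $l_\beta\partial^\epsilon h_\alpha$ with $|\epsilon|=|\alpha|+|\beta|-|\gamma|\ge1$. So we may assign the integer $-|\gamma|$ to this equation, $2+|\beta|$ to $l_\beta$, and $N+|\alpha|$ to $h_\alpha$.

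Only terms whose undifferentiated factor is a leading coefficient contribute to the symbol. Hence the symbol is found by linearizing at the frozen operators $H(\partial)$ and $Q(\partial)$ in the direction $\mathrm e^{\mathrm i\kappa\cdot x}A(\partial)$, $\mathrm e^{\mathrm i\kappa\cdot x}B(\partial)$. Its kernel consists of the pairs of polynomials with
\[
B(\eta)\big(H(\eta+\mathrm i\kappa)-H(\eta)\big)=A(\eta)\big(Q(\eta+\mathrm i\kappa)-Q(\eta)\big),
\]
where $\deg B\le N$ and $A=w'\eta_\zeta\eta_{\bar\zeta}+h'\eta_{\bar\zeta}+v'$.

Let $\kappa\neq0$ be real. The function $\ell(\eta)=H(\eta+\mathrm i\kappa)-H(\eta)$ is affine, and its zero line misses the origin. On this line, $\eta+\mathrm i\kappa$ is the image of $\eta$ under the reflection in $\kappa^\perp$. If $\ell$ divided $Q(\eta+\mathrm i\kappa)-Q(\eta)$, then by homogeneity $Q$ would be invariant under this reflection. So $\ell$ divides $A$.

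Both $\eta_\zeta$ and $\eta_{\bar\zeta}$ occur in $\ell$, since $\kappa$ is real. But $A$ contains none of the monomials $\eta_\zeta^2$, $\eta_{\bar\zeta}^2$ and $\eta_\zeta$. This forces $A=0$, and then $B=0$. Now Lemma~\ref{lem:morrey} applies.
\end{proof}

Formal quantizations may contain terms of lower degree than $H$ and $Q$. To exclude them we need a classical companion of this theorem. Call a tangent direction \emph{critical} if the corresponding unit covectors are critical points of $Q$ on the unit circle of the fibre. We identify vector fields with functions linear in the momenta.

\begin{lemma}\label{lem:classical}
Let $Q$ be cubic with $\{H,Q\}=0$. Suppose $\{H+V,Q+X\}=0$ for a function $V$ and a vector field $X$. If at some point $X$ is not a complex multiple of a critical direction, then $(H,Q)$ is analytic there.
\end{lemma}

\begin{proof}
In isothermal coordinates $H=w|\eta|^2$, where $\eta$ is the momentum. The bracket relation is a first-order system for $w$, $V$ and the coefficients of $Q$ and $X$. The kernel of its symbol is given by
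\[
B(\eta)\;\kappa\cdot\partial_\eta H=\big(w'|\eta|^2+V'\big)\big(\kappa\cdot\partial_\eta Q+\kappa(X)\big),
\]
where $B$ is the variation of $Q+X$. On the line $\kappa\cdot\partial_\eta H=0$, the last factor vanishes identically only if $\ker\kappa$ is a critical direction and $\kappa(X)=0$. This is excluded by hypothesis. Thus $w'=V'=0$ and $B=0$, and Lemma~\ref{lem:morrey} applies.
\end{proof}

\section{Geodesic Flows}\label{sec:geodesic}

Smooth perturbations of the round sphere with integrals of higher degree are due to Kiyohara \cite{Kiy}. We need to control where they fail to be analytic, so we give a construction adapted to this purpose.

Let $e_1,e_2$ be a local orthonormal frame with momenta $p_1,p_2$ and dual coframe $e^1,e^2$. Define $k$ and $\delta$ by $\D e^1=k\,e^1\wedge e^2$ and $\D e^2=\delta\,e^1\wedge e^2$. For $H=\frac12(p_1^2+p_2^2)$ we have
\begin{equation}\label{eq:spray}
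\{H,\cdot\}=p_1e_1+p_2e_2+(kp_1+\delta p_2)(p_2\partial_{p_1}-p_1\partial_{p_2}).
\end{equation}
If $k=0$, then
\begin{equation}\label{eq:Q}
Q=p_2^2\,(ap_1+bp_2)
\end{equation}
commutes with $H$ if and only if
\begin{equation}\label{eq:ab}
e_1(a)=2\delta a,\qquad e_2(a)+e_1(b)=3\delta b,\qquad e_2(b)=-\delta a.
\end{equation}
In terms of forms, $k=0$ and \eqref{eq:ab} read
\begin{equation}\label{eq:forms}
\begin{gathered}
\D e^1=0,\qquad \D a\wedge e^2=2a\,\D e^2,\\
\D b\wedge e^2-\D a\wedge e^1=3b\,\D e^2,\qquad \D b\wedge e^1=a\,\D e^2.
\end{gathered}
\end{equation}
The point is that, for fixed functions $a$ and $b$, these equations are linear in the coframe.

\begin{proposition}\label{prop:metric}
Arbitrarily $C^\infty$-close to the round metric there is a smooth metric on $S^2$ with an independent cubic integral $Q$ and an open disc $U\subset S^2$ with the following properties.
\begin{enumerate}
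\item[(i)] On $U$ the integral has the form \eqref{eq:Q} in a frame with $k=0$. The functions $a,b,\delta$ vanish nowhere on $U$, and $(a,b)$ are coordinates on $U$.
\item[(ii)] The pair $(H,Q)$ is analytic at no point of $U$.
\end{enumerate}
\end{proposition}

\begin{proof}
In polar coordinates $(\rho,\lambda)$ on the round sphere, a solution of \eqref{eq:forms} is
\[
e_0^1=\D\rho,\quad e_0^2=\sin\rho\,\D\lambda,\quad
a=\varepsilon\sin^2\!\rho\,\sin\lambda,\quad
b=\sin^3\!\rho+\varepsilon\sin^2\!\rho\,\cos\rho\,\cos\lambda.
\]
Its integral $p_\lambda^2\big(p_\lambda+\varepsilon(\sin\lambda\,p_\rho+\cot\rho\,\cos\lambda\,p_\lambda)\big)$ is a product of Killing fields, hence smooth at the poles. We keep $a$ and $b$ and perturb the coframe.

On the $(a,b)$-plane consider the forms
\[
\eta^1=-aD\,\D a+Z\,\D b,\qquad \eta^2=-(Z+3bD)\,\D a+2aD\,\D b,
\]
where the functions $Z$ and $D$ solve
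\begin{equation}\label{eq:hodo}
\partial_aZ+a\,\partial_bD=0,\qquad \partial_bZ+2a\,\partial_aD+3b\,\partial_bD+4D=0.
\end{equation}
These equations say that $\D\eta^1=0$ and $\D\eta^2=D\,\D a\wedge\D b$. It follows at once that $\eta^1,\eta^2$ satisfy \eqref{eq:forms}.

The characteristic form of \eqref{eq:hodo} is $2a\kappa_1^2+3b\kappa_1\kappa_2-a\kappa_2^2$, so the system is strictly hyperbolic off the origin. The segment $\Sigma=\{0\}\times[\frac14,2]$ lies on a characteristic of one family and is transversal to the other. Choose analytic characteristic coordinates $(\alpha,\beta)$ near $\Sigma$ with $\alpha=0$ and $\beta=b$ on $\Sigma$. After an invertible linear change of the unknowns with analytic coefficients, the system becomes
\[
\partial_\alpha W_1=c_{11}W_1+c_{12}W_2,\qquad \partial_\beta W_2=c_{21}W_1+c_{22}W_2.
\]
The $c_{ij}$ are analytic near a rectangle $|\alpha|\le\alpha_0$, $\frac14\le\beta\le2$.

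Let $\psi$ be a real smooth function which vanishes for $\beta\le\frac12$ and is nowhere analytic on $(\frac12,1)$. By Picard iteration, the Goursat problem
\[
W_1(0,\beta)=\psi(\beta),\qquad W_2(\alpha,\tfrac14)=0
\]
has a unique smooth solution $W$ on the rectangle. It vanishes for $\beta\le\frac12$.

Suppose $W$ is analytic near $(\alpha_1,\beta_1)$. It also solves the Goursat problem with data $W_1(\alpha_1,\cdot)$ and $W_2(\cdot,\beta_1)$. For this problem the Picard iteration converges uniformly for $|\alpha|\le\alpha_0$ and complex $\beta$ near $\beta_1$, and the iterates are holomorphic in $\beta$. So $\psi$ is analytic at $\beta_1$. Thus $W$ is nowhere analytic in the band $\frac12<\beta<1$.

Fix $0<\varepsilon<\frac12$ so small that $[-\varepsilon,\varepsilon]\times[\frac13,\frac32]$ lies in the interior of the rectangle, with $|\beta-b|<\frac1{20}$ there. Pull back $\eta^1,\eta^2$ to the region $b>\frac13$ of the sphere. They vanish where $b<\frac25$, so they extend by zero to $S^2$ and vanish near the poles. After multiplying $\psi$ by a small non-zero constant,
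\[
e^i=e_0^i+(a,b)^*\eta^i
\]
is a coframe away from the poles, as close to the round one as we wish. It solves \eqref{eq:forms}. The resulting metric and its integral \eqref{eq:Q} are unchanged near the poles, hence smooth on $S^2$. In almost every fibre $Q$ is a non-zero cubic form, so $H$ and $Q$ are independent almost everywhere.

The open set where $\frac35<b<\frac45$, $a\ne0$, $\D a\wedge\D b\ne0$ and $\cot\rho\ne0$ is non-empty, as one sees near $\lambda=0$. Let $U$ be a small disc with closure in this set. The round coframe has $\delta=\cot\rho$, so (i) holds if the perturbation is small.

If $(H,Q)$ were analytic at a point of $U$, then so would be the double zero direction $e_1$ of $Q$, the coframe, and the functions $a,b$. Hence $e^1$ would be analytic in the coordinates $(a,b)$. The same is true of $e_0^1$. So $\eta^1$ would be analytic, and with it $Z$, $D$ and $W$. This contradicts $\frac12<\beta<1$ and proves (ii).
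\end{proof}

\begin{lemma}\label{lem:potential}
In this situation, let $V$ be a function and $X$ a vector field on $U$ with $\{H+V,Q+X\}=0$. Then $X=0$ and $V$ is constant.
\end{lemma}

\begin{proof}
Separating degrees gives $\{H,X\}+\{V,Q\}=0$ and $X(V)=0$. The critical directions are the zeros of $p_2(2ap_1^2+3bp_1p_2-ap_2^2)$. These are three distinct real lines depending smoothly on the point. By Lemma~\ref{lem:classical} and (ii), $X$ is everywhere a multiple of one of them.

Suppose that $X\neq0$ somewhere. Nearby we have $X=\phi\tilde e_1$, where $\phi$ has no zeros and $\tilde e_1,\tilde e_2$ is an orthonormal frame with $\tilde e_1$ critical. In this frame
\[
Q=q_0\tilde p_1^3+q_2\tilde p_1\tilde p_2^2+q_3\tilde p_2^3.
\]
By \eqref{eq:spray}, the coefficients of $\tilde p_1^4$ and $\tilde p_1^3\tilde p_2$ in $\{H,Q\}=0$ give
\begin{equation}\label{eq:q0}
\tilde e_1(q_0)=0,\qquad \tilde e_2(q_0)=\tilde k\,(2q_2-3q_0).
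\end{equation}
The equations for $V$ and $X$ become
\begin{equation}\label{eq:VX}
\tilde e_1(V)=\tilde e_1(\phi)=0,\qquad
\tilde e_2(\phi)+\tilde k\phi=2q_2\,\tilde e_2(V),\qquad
\tilde\delta\phi=3q_3\,\tilde e_2(V).
\end{equation}
So $V$ and $\phi$ are functions of a local first integral $\tau$ of $\tilde e_1$ with $\D\tau\neq0$. A prime denotes the derivative with respect to $\tau$.

If the critical direction is that of $e_1$, we use the original frame. Then $\phi'=2aV'$. Applying $e_1$ and using \eqref{eq:ab} gives $\delta aV'=0$. So $V'=0$, and \eqref{eq:VX} gives $\delta\phi=0$, a contradiction.

For the other two directions we have $q_0\ne0$. Locally $q_0$ is a smooth function of $(a,b)$, homogeneous of degree one. Hence $\D q_0\ne0$, and we can take $\tau=q_0$. Then \eqref{eq:q0} and \eqref{eq:VX} give
\[
(\phi'-2q_2V')(2q_2-3q_0)+\phi=0.
\]
Along an integral curve of $\tilde e_1$ this is a polynomial equation for $q_2$ with constant coefficients. It is non-trivial since $\phi\neq0$, so $q_2$ is constant along the curve. As $Q$ has a double zero, $4q_2^3+27q_0q_3^2=0$, and $q_3$ is constant too. But $q_0,q_2,q_3$ determine $(a,b)$ up to signs. Thus $(a,b)$ is constant along the curve, contradicting (i).

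We conclude that $X=0$ and $\{V,Q\}=0$. The forms $\partial_{p_1}Q$ and $\partial_{p_2}Q$ are linearly independent, so $\D V=0$.
\end{proof}

\begin{proof}[Proof of Main Theorem~\ref{thm:B}]
Take the metric of Proposition~\ref{prop:metric}. We show that $(H,Q)$ has no quantization on any neighbourhood of the zero section of $T^*U$. Let $(F,G)$ be one, and expand it along the zero section as in Section~\ref{sec:prelim}.

For the moment give the momenta weight one and $\nu$ weight two. Then
\[
F=(H+\nu V)+(\text{weight}\ge3),\qquad
G=\nu V_0+(Q+\nu X)+(\text{weight}\ge4),
\]
with functions $V,V_0$ and a vector field $X$ on $U$. The term with $\nu^{i+j}$ in \eqref{eq:std} raises the weight by $i+j$. Hence the components of lowest weight of commuting elements Poisson commute. This first gives $\{H,V_0\}=0$, so $V_0$ is a constant, and we subtract $\nu V_0$ from $G$. It then gives $\{H+\nu V,Q+\nu X\}=0$. By Lemma~\ref{lem:potential}, $X=0$ and $V$ is a constant, and we subtract $\nu V$ from $F$.

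Now return to the grading by degree. The lowest component of $F$ is an operator $F_{(2)}$ with principal symbol $H$. We have $G_{(0)}=G_{(1)}=0$, and $G_{(2)}$ is a function because $X=0$. It commutes with $F_{(2)}$, so it is constant and can be subtracted. Then $G_{(3)}$ has principal symbol $Q$ and commutes with $F_{(2)}$.

A reflection preserving $Q=p_2^2(ap_1+bp_2)$ preserves its double zero. It is therefore $p_1\mapsto-p_1$ or $p_2\mapsto-p_2$, and both are excluded by $ab\neq0$. Theorem~\ref{thm:analytic} shows that $(H,Q)$ is analytic on $U$, contradicting (ii).

Finally, let $M$ be a closed symplectic four-manifold with a Lagrangian sphere, for instance $S^2\times S^2$ with factors of equal area. By Weinstein's neighbourhood theorem, $\{H<2h\}\subset T^*S^2$ embeds into $M$ for some $h>0$. Choose a smooth function $\chi$ on $[0,\infty)$ which equals one near zero, is positive on $[0,1)$ and vanishes on $[1,\infty)$, such that $(s\chi(s))'$ has only one zero in $(0,1)$. The pair $\chi(H/h)\cdot(H,Q)$ extends by zero to a commuting pair on $M$. It is independent almost everywhere on $\{H<h\}$.

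By Vitali's covering theorem, the complement of $\{H\le h\}$ is, up to a null set, a countable disjoint union of closed Darboux balls $\{|\zeta_1|^2+|\zeta_2|^2\le h_i\}$. On the $i$-th ball add the pair
\[
\epsilon_i\,\chi\big((|\zeta_1|^2+|\zeta_2|^2)/h_i\big)\cdot\big(|\zeta_1|^2,|\zeta_2|^2\big),
\]
with $\epsilon_i>0$ so small that the sum converges in $C^\infty(M)$. The result is a completely integrable system on $M$. It agrees with $(H,Q)$ near the Lagrangian sphere, so it has no quantization.
\end{proof}

We close by returning to symmetries. The flows in Main Theorem~\ref{thm:B} are complete, so they define Hamiltonian actions of the group $\R^2$. For these actions not even \eqref{eq:cov} can be solved, let alone with an invariant star product. The same conclusion holds, modulo $O(\hbar^\infty)$, in any semiclassical operator calculus whose full symbols are power series in $\hbar$ and compose by a star product.

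\end{document}
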